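\documentclass[11pt,a4paper]{amsart}
\usepackage{mathrsfs,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\labelenumi}{(\roman{enumi})}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Var}{\operatorname{Var}}

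\begin{document}

\title[Momentum scarring in rational polygons]{Almost all eigenfunctions of a rational polygon are scarred in momentum space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fourier transforms of an orthonormal basis of Dirichlet eigenfunctions of a rational polygon define probability measures on the circle of directions. We prove that, along a density-one subsequence, these measures concentrate on sets of vanishing length. Outside large clusters of eigenvalues the concentration is visible at macroscopic resolution, so that the typical limit is a singular measure. For almost every aspect ratio of a right-angled polygon or a translation surface no condition on clusters is needed. In particular, these systems are not quantum ergodic.
\end{abstract}

\maketitle

\section{Introduction}

Billiards in rational polygons lie between the integrable and the chaotic systems, and it is a basic problem of quantum chaos to describe their eigenfunctions. Marklof and Rudnick \cite{MR} proved that almost all of them are uniformly distributed in configuration space. They observed that the scarring predicted by Bogomolny and Schmit \cite{BS} can therefore affect a typical eigenfunction only through its momentum. The purpose of this paper is to show that typical eigenfunctions are indeed scarred in momentum.

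By a polygon we mean a bounded connected open set $D\subset\R^2$ whose boundary is a finite union of segments; holes and slits are allowed. It is \emph{rational} if the linear parts of the reflections in its sides generate a finite group $\Gamma$. Let $E_1\le E_2\le\cdots$ be the Dirichlet eigenvalues of $D$, and let $\{\psi_n\}$ be an orthonormal basis of eigenfunctions, extended by zero to the plane. The \emph{momentum distribution} of $\psi_n$ is the probability measure
\begin{equation}\label{mu}
\mu_n(\Theta)=\frac1{(2\pi)^2}\int_{\xi/|\xi|\in\Theta}|\widehat\psi_n(\xi)|^2\,d\xi,\qquad \Theta\subset S^1 .
\end{equation}
The basis is \emph{quantum ergodic} if a density-one subsequence equidistributes in the phase space $D\times S^1$. Along such a subsequence $\mu_n$ tends to the uniform measure. This happens for all ergodic billiards \cite{ZZ}.

In a rational polygon a classical trajectory takes only finitely many directions. This conservation law does not carry over to the eigenfunctions, because the vertices diffract. Heuristically, the probability of a large deflection becomes of order one at just the time needed to resolve individual eigenvalues.

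To state the results, call a probability measure on $S^1$ \emph{$(\epsilon,J)$-concentrated} if it gives mass at least $1-\epsilon$ to a union of at most $J$ closed arcs of total length at most $\epsilon$. For fixed $\epsilon$ and $J$ this property passes to weak limits. A measure is singular with respect to Lebesgue measure if and only if for every $\epsilon>0$ it is $(\epsilon,J)$-concentrated for some $J$. Call a set $\cN\subset\N$ \emph{unclustered} if
\[
\sup_E\#\{n\in\cN: E\le E_n\le E+1\}<\infty .
\]
An example is the set of $n$ with $E_{n+1}-E_n\ge\delta$, for any $\delta>0$. Recall that the mean level spacing is constant, by Weyl's law.

\begin{theorem}\label{main}
Let $D$ be a rational polygon and $\{\psi_n\}$ any orthonormal basis of Dirichlet eigenfunctions.
\begin{enumerate}
\item There are a density-one sequence $n_j$ and sets $\Theta_j\subset S^1$ such that $|\Theta_j|\to0$ and $\mu_{n_j}(\Theta_j)\to1$.
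\item If $\cN$ is unclustered, then for every $\epsilon>0$ there is a $J$ such that
\[
\limsup_{N\to\infty}\frac1N\#\{n\in\cN,\ n\le N:\ \mu_n\text{ is not $(\epsilon,J)$-concentrated}\}\le\epsilon .
\]
\end{enumerate}
\end{theorem}

The sets in (i) may become finer as the energy grows. The point of (ii) is that $J$ does not depend on $n$, so that the concentration survives in the semiclassical limit. It shows that quantum ergodicity is incompatible with any non-degenerate level spacing distribution.

\begin{corollary}\label{cor}
If a rational polygon has a quantum ergodic eigenbasis, then $E_{n+1}-E_n\to0$ along a density-one sequence.
\end{corollary}

When the polygon can be stretched, the condition on the spectrum can be removed. Put $D_t=\{(x_1,x_2/\sqrt t):x\in D\}$.

\begin{theorem}\label{stretch}
Let $D$ be a polygon whose sides are horizontal or vertical. For almost every $t>0$ there is a sequence $N_i\to\infty$ with the following property. For every orthonormal eigenbasis of $D_t$ and every $\epsilon>0$ there is a $J$ such that
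\[
\limsup_{i\to\infty}\frac1{N_i}\#\{n\le N_i:\ \mu_n\text{ is not $(\epsilon,J)$-concentrated}\}\le\epsilon .
\]
Consequently any weak limit of $\mu_n$ along a sequence of positive lower density is singular, and $D_t$ has no quantum ergodic eigenbasis.
\end{theorem}

This applies, for instance, to L-shaped tables and to rectangles with barriers. It shows that the theorem of Marklof and Rudnick cannot be lifted to phase space.

The proofs do not use periodic orbits. We quantize the direction of motion by an operator $A$ whose commutator with the resolvent of the Laplacian has \emph{finite rank}; the commutator comes entirely from the vertices. Our main tool, Theorem~\ref{abstract}, says that for any such pair of operators the spectral measure of $A$ in a typical unclustered eigenstate is nearly singular. We prove it by magnifying the pair at a random point and a random scale, in the spirit of Furstenberg \cite{Fu}, and applying a uniqueness theorem for boundary values of holomorphic functions. That such uniqueness theorems can exclude absolutely continuous spectrum is familiar from Kotani's work \cite{Ko}. The idea of controlling clusters by varying the domain, used for Theorem~\ref{stretch}, is due to Hassell \cite{Ha}.

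Rational polygons entered quantum chaos with the work of Richens and Berry \cite{RB}. Numerically, their levels typically repel \cite{BGS,LB}, which is the opposite of the alternative left open by Corollary~\ref{cor}. Bogomolny and Schmit \cite{BS} constructed ``superscar'' states along families of periodic orbits. They also found numerically that the eigenfunctions of a barrier billiard are fractal in momentum space, with dimension close to $1/2$. Random matrix models for barrier billiards are derived in \cite{Bo}.

On the rigorous side, Friedland and Uebersch\"ar \cite{FU} constructed quasimodes, of spectral width $O(E^{3/8+\epsilon})$, that localize in momentum. For true eigenfunctions, momentum scarring and multifractality have been established for point scatterers on tori \cite{KuU,KeU}, where the eigenfunctions are explicit Green's functions. The recent extension of \cite{MR} by Hippi and Mikkelsen \cite{HM} concerns configuration space.

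\subsection*{Remarks}
\begin{enumerate}
\item Some hypothesis on clusters is needed in Theorem~\ref{main}(ii). The square has large multiplicities, and the lattice points on most circles equidistribute \cite{EH}. A basis in which all product eigenfunctions of the same energy appear with equal weights has $\mu_n$ tending to the uniform measure along a density-one sequence.

\item The results hold, with the same proofs, for Neumann conditions. We prove them also for the Laplacian of an arbitrary translation surface. Every such surface can be stretched, so Theorem~\ref{stretch} applies to all of them, in every genus.

\item We do not determine the dimension of the limiting measures, nor whether they have atoms. In particular we do not prove localization on finitely many directions, which is the form given to the superscar conjecture in \cite{FU}. Nor do we verify that a specific non-integrable polygon has an unclustered set of positive density.
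\end{enumerate}

\section{Background on translation surfaces}\label{background}

A translation surface $X$ is a compact connected surface made by gluing the sides of finitely many plane polygons $D_1,\dots,D_p$ in pairs by translations. Let $\Sigma$ be the set of vertices. The derivatives $\partial_1,\partial_2$ are defined on all of $X\setminus\Sigma$. We write $H$ for the non-negative Laplacian, that is, the operator of the form $\|\nabla u\|^2$ on $W^{1,2}(X)$. The space $C_c^\infty(X\setminus\Sigma)$ is dense in $W^{1,2}(X)$.

A rational polygon $D$ unfolds to a translation surface made of the copies $\gamma D$, $\gamma\in\Gamma$, on which $\Gamma$ acts by isometries \cite{MT}. The Dirichlet Laplacian of $D$ is the restriction of $H$ to
\[
\cH=\{u\in L^2(X):u\circ\gamma=(\det\gamma)\,u\text{ for all }\gamma\in\Gamma\}.
\]
The group $\Gamma$ is dihedral, of order $2q$ say, and we choose the axes so that it contains the reflection in the horizontal axis. For a general translation surface we take $\Gamma$ trivial, $q=1$ and $\cH=L^2(X)$. In both cases $\{\psi_n\}$ is an orthonormal eigenbasis of $\cH$. We will use Weyl's law, $E_n\sim\mathrm{const}\cdot n$, and its local form
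\begin{equation}\label{weyl}
\frac1N\sum_{n\le N}\int_Xf|\psi_n|^2\longrightarrow\frac1{\area(X)}\int_Xf,\qquad f\in C_c\Big(\bigcup_iD_i\Big).
\end{equation}

By restricting to the $D_i$ and extending by zero, we regard $L^2(X)$ as a subspace of $L^2(\R^2)^p$. For a general translation surface we define $\mu_n$ by summing \eqref{mu} over the $p$ components. For a function $a(\theta)$ on $S^1$, let $\Op(a)$ be the Fourier multiplier $a(\arg\xi)$ on $L^2(\R^2)^p$. If $a$ is real and $\Gamma$-invariant, then in both cases the push-forward $a_*\mu_n$ is the spectral measure of $\Op(a)$ in the state $\psi_n$.

\subsection{Quantizing the direction}
Consider the Riesz transforms
\[
V_\pm=-\ii(\partial_1\pm\ii\partial_2)(H+1)^{-1/2}.
\]
Integration by parts gives $\|(\partial_1\pm\ii\partial_2)u\|=\|\nabla u\|$ on $W^{1,2}(X)$, so that
\begin{equation}\label{isom}
V_\pm^*V_\pm=1-(H+1)^{-1}.
\end{equation}
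We use two operators $A$, each with a symbol $a$. The first is
\begin{equation}\label{A1}
A=\tfrac14\big(V_+^q+V_-^q+V_+^{*q}+V_-^{*q}\big),\qquad a(\theta)=\cos q\theta .
\end{equation}
The second, used only when $\Gamma$ consists of diagonal matrices, is
\begin{equation}\label{A2}
A=\tfrac14(V_+-V_-)^*(V_+-V_-),\qquad a(\theta)=\sin^2\theta .
\end{equation}
Both are self-adjoint contractions commuting with $\Gamma$, so they preserve $\cH$. The next lemma rests on the well-known finiteness of the deficiency indices at conical points; compare \cite{Fo,HK}.

\begin{lemma}\label{finite rank}
The commutator $[(H+1)^{-1},A]$ has finite rank.
\end{lemma}

\begin{proof}
Put $R=(H+1)^{-1}$. The bounded operators whose commutator with $R$ has finite rank form a $*$-algebra, so it suffices to treat $\partial_sR^{1/2}$, $s=1,2$. Every vector in the range of its commutator with $R$ has the form $u=\partial_sRg-R\partial_sg$ with $g\in W^{1,2}(X)$. Thus $u\in L^2(X)$ and $(1-\Delta)u=0$ on $X\setminus\Sigma$.

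Near a vertex of total angle $2\pi m$, separation of variables gives
\[
u=\sum_{j\in\Z}\big(a_jI_{|j|/m}(r)+b_jK_{|j|/m}(r)\big)\e^{\ii j\theta/m},
\]
with modified Bessel functions $I$ and $K$. Square integrability forces $b_j=0$ for $|j|\ge m$. If the remaining $b_j$ vanish at every vertex, then $u\in W^{1,2}(X)$, so $(H+1)u=0$ and $u=0$. Hence $u$ is determined by finitely many coefficients.
\end{proof}

Let $\nu_n$ be the spectral measure of $A$ in the state $\psi_n$, and let $P_\delta(x)=\pi^{-1}\delta/(x^2+\delta^2)$ be the Poisson kernel. Then $\nu_n$ describes the momentum distribution down to the scale $E_n^{-1/2}$.

\begin{lemma}\label{comparison}
Let $\chi\in C_c^\infty(\bigcup_iD_i)$, $0\le\chi\le1$. For $E_n\ge1$ and $0<\delta\le1$,
\[
\|(\nu_n-a_*\mu_n)*P_\delta\|_{L^1}\le8\|(1-\chi^2)\psi_n\|+\frac{C_\chi}{\delta\sqrt{E_n}}.
\]
\end{lemma}

\begin{proof}
Put $k=\sqrt{E_n}$; constants may depend on $\chi$. For $v\in L^2(\R^2)^p$ with Fourier support in the annulus $k/2\le|\xi|\le2k$, let
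\[
\|v\|_*=\|v\|+k^{-1}\|(\Delta+k^2)v\|.
\]
Then $\chi v\in C_c^\infty(X\setminus\Sigma)$ and $\|(H-k^2)\chi v\|\le Ck\|v\|_*$. Therefore $\|(\sqrt{H+1}-k)\chi v\|\le C\|v\|_*$. Applying $k^{-1}V_\pm$, we get
\[
V_\pm\chi v=-\ii k^{-1}(\partial_1\pm\ii\partial_2)(\chi v)+O(\|v\|_*/k)=\chi\Op(\e^{\pm\ii\theta})v+O(\|v\|_*/k).
\]
Also $\|(H+1)^{-1}\chi v\|\le C\|v\|_*/k$. So \eqref{isom} gives the corresponding formula for $V_\pm^*$, with symbol $\e^{\mp\ii\theta}$. These multipliers preserve $\|\cdot\|_*$, and hence
\begin{equation}\label{intertwine}
\|A\chi v-\chi\Op(a)v\|\le C\|v\|_*/k .
\end{equation}

For a self-adjoint operator $B$ and a vector $f$, put
\[
s_{B,f}(x)=\sqrt{\delta/\pi}\,\|(B-x-\ii\delta)^{-1}f\|.
\]
Its square is the spectral measure of $f$ convolved with $P_\delta$, so $\|s_{B,f}\|_{L^2}=\|f\|$. Applying \eqref{intertwine} to $g=(\Op(a)-x-\ii\delta)^{-1}v$ gives
\[
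\|(A-x-\ii\delta)^{-1}\chi v\|\le\|g\|+C\|g\|_*/(k\delta).
\]
Thus $s_{A,\chi v}\le s_{\Op(a),v}$ up to a function of $L^2$ norm at most $C\|v\|_*/(k\delta)$.

Now let $v$ be the part of $\chi\psi_n$ with frequencies in the annulus. Since $\|(\Delta+k^2)\chi\psi_n\|\le Ck$, we have $\|v\|_*\le C$ and $\|v-\chi\psi_n\|\le C/k$. So both $v$ and $\chi v$ are within $\|(1-\chi^2)\psi_n\|+C/k$ of $\psi_n$. It follows that
\[
s_{A,\psi_n}\le s_{\Op(a),\psi_n}+h,\qquad\|h\|_{L^2}\le2\|(1-\chi^2)\psi_n\|+C/(k\delta).
\]
The function $s_{A,\psi_n}^2-s_{\Op(a),\psi_n}^2$ has integral zero, and its positive part has integral at most $2\|h\|_{L^2}$. This proves the lemma.
\end{proof}

By \eqref{weyl}, the mean of $\|(1-\chi^2)\psi_n\|$ over $n$ can be made arbitrarily small by the choice of $\chi$. So for each fixed $\delta\in(0,1]$,
\begin{equation}\label{fixed delta}
\frac1N\sum_{n\le N}\|(\nu_n-a_*\mu_n)*P_\delta\|_{L^1}\longrightarrow0 .
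\end{equation}

\subsection{Eigenvalues in short windows}
The following weak form of the Duistermaat--Guillemin theorem \cite{DG} is needed only for Theorem~\ref{main}(i). Write $k_n=\sqrt{E_n}$.

\begin{lemma}\label{windows}
There is a constant $K$ such that for all $T\ge1$ and $\epsilon>0$ there is a set $\cN$, whose complement has upper density at most $\epsilon$, with
\[
\#\{n\in\cN:k\le k_n\le k+1/T\}\le Kk/T\qquad\text{for all }k\ge0 .
\]
\end{lemma}

\begin{proof}
By completing the basis and using Weyl's law, we may assume $\cH=L^2(X)$. It suffices to treat large $k$, since we may remove finitely many elements from $\cN$.

Let $b$ be a smooth real radial function on $\R^2$, supported in $|x|<s$, with $\|b\|=1$. Let $U$ be the set of $(y,\omega)\in X\times S^1$ with the following property: the disc of radius $s$ about $y$, moved in direction $\omega$ for times $|t|\le T$, remains an embedded flat disc in $X\setminus\Sigma$, and overlaps its initial position only as it would in the plane. Almost every trajectory avoids $\Sigma$ and is not periodic. So the measure of the complement of $U$ tends to zero with $s$.

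For $(y,\omega)\in U$ and $\xi=|\xi|\omega$ with $|\xi|\ge1$, put $e_{y,\xi}(x)=b(x-y)\e^{\ii\xi\cdot(x-y)}$. Let
\[
w_n=\frac1{(2\pi)^2}\iint|\langle\psi_n,e_{y,\xi}\rangle|^2\,dy\,d\xi,
\]
where the integral is over those $(y,\xi)$ that also satisfy $||\xi|-k_n|\le\Lambda$. Plancherel's theorem gives $w_n\le1$. On the other hand $\|(\sqrt H-|\xi|)e_{y,\xi}\|\le C_b$, so
\[
\sum_{k_n\le k+\Lambda}w_n\ge\frac{|U|(k^2-1)}{8\pi^2}\Big(1-\frac{C_b^2}{\Lambda^2}\Big).
\]
Choose $s$ small and then $\Lambda$ large. By Weyl's law, the complement of $\cN=\{n:w_n\ge\frac12\}$ then has upper density at most $\epsilon$.

Let $\sigma_{y,\xi}$ be the spectral measure of $L_\xi=(H-|\xi|^2)/(2|\xi|)$ in the state $e_{y,\xi}$. By Duhamel's formula, for $|t|\le T$,
\[
\e^{-\ii tL_\xi}e_{y,\xi}=b(x-y-t\omega)\e^{\ii\xi\cdot(x-y)}+O(1/|\xi|).
\]
So on $[-T,T]$ the Fourier transform of $\sigma_{y,\xi}$ agrees, up to $O(1/|\xi|)$, with that of a fixed probability measure, namely the spectral measure of $-\ii\partial_1$ in the state $b$.

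Fix a Schwartz function $F\ge0$ with $F\ge1$ on $[-2,2]$ and $\widehat F$ supported in $[-1,1]$. Suppose $k$ is large, $k\le k_n\le k+1/T$ and $||\xi|-k|\le\Lambda+1$. Then the eigenvalue of $L_\xi$ on $\psi_n$ is within $2/T$ of $k-|\xi|$. Hence
\begin{align*}
\sum_{k\le k_n\le k+1/T}w_n&\le\frac1{(2\pi)^2}\iint_{||\xi|-k|\le\Lambda+1}\int F\big(T(\lambda-k+|\xi|)\big)\,d\sigma_{y,\xi}(\lambda)\,dy\,d\xi\\
&\le\frac{\area(X)}{2\pi}\,\frac kT\int F+O_{T,b,\Lambda}(1).\qedhere
\end{align*}
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{stretch}}\label{deduction}

For a probability measure $\nu$ on $\R$ put
\[
m(\nu,\delta)=\int_\R\min(1,\nu*P_\delta)\,dx\le1 .
\]
By Jensen's inequality this is non-decreasing in $\delta$. It is small when $\nu$ looks singular at resolution $\delta$. Indeed, partition $\R$ into intervals $I$ of length $\delta$. Then $m(\nu,\delta)\ge\sum_I\min(\delta,\nu(I)/2\pi)$. So the intervals with $\nu(I)\ge2\pi\delta$ have total length at most $m(\nu,\delta)$, and the others have total mass at most $2\pi m(\nu,\delta)$. Taking preimages under either of our symbols $a$, we find that
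\begin{equation}\label{conc}
\mu_n\text{ is }\big(C\sqrt{m(a_*\mu_n,\delta)},\,C/\delta\big)\text{-concentrated}.
\end{equation}
By Markov's inequality, it therefore suffices to make the mean of $m(a_*\mu_n,\delta)$ arbitrarily small. This is done by the following general result, proved in \S\ref{proof abstract}.

\begin{theorem}\label{abstract}
For all $r,K\ge1$ and $\epsilon>0$ there is an $\eta\in(0,1)$ with the following property. Let $H\ge0$ be any self-adjoint operator with compact resolvent, with eigenvalues $E_n$ and orthonormal eigenbasis $\{\psi_n\}$. Let $A$ be self-adjoint with
\[
\|A\|\le1,\qquad\rank\,[(H+1)^{-1},A]\le r,
\]
and let $\nu_n$ be its spectral measure in the state $\psi_n$. Let $1\le Y_0\le\eta M$, and assume that $\#\{n:E_n\le2M\}\le KM$. Let $\cN\subset\{n:E_n\le M\}$ be such that each interval of length $Y_0$ contains $E_n$ for at most $KY_0$ indices $n\in\cN$. Then
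\[
\sum_{n\in\cN}m(\nu_n,\eta/Y_0)\le\epsilon M .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
We apply Theorem~\ref{abstract} on $\cH$ to the operator \eqref{A1}, as Lemma~\ref{finite rank} allows.

For (ii), take $Y_0=1$. Given $\epsilon>0$, Theorem~\ref{abstract} and \eqref{fixed delta} provide a fixed $\eta$ such that $\sum_{n\in\cN,\,E_n\le M}m(a_*\mu_n,\eta)\le2\epsilon M$ for all large $M$. Since $\epsilon$ is arbitrary, \eqref{conc} gives the claim.

For (i), let $K$ be at least twice the constant of Lemma~\ref{windows}, and large enough for the counting hypothesis of Theorem~\ref{abstract}. Given $\epsilon$, take $\eta$ from that theorem. Choose $\chi$ so that the mean of $\|(1-\chi^2)\psi_n\|$ is eventually below $\epsilon$. Then choose $T\ge1$ with $C_\chi/(\eta T\sqrt\epsilon)\le\epsilon$, and take $\cN$ from Lemma~\ref{windows}.

For large $M$ put $Y_0=\sqrt M/T$ and $\delta=\eta/Y_0$. An interval $[k^2,k'^2]\subset[0,M]$ of length $Y_0$ contains at most
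\[
\big(T(k'-k)+1\big)\frac{Kk'}{2T}\le KY_0
\]
eigenvalues with index in $\cN$. So Theorem~\ref{abstract} applies. For $E_n\ge\epsilon M$, the last term in Lemma~\ref{comparison} is at most $\epsilon$. Altogether $\sum_{E_n\le M}m(a_*\mu_n,\delta)\le C\epsilon M$, with $C$ independent of $\epsilon$.

By \eqref{conc} it follows that, for each $\epsilon_0>0$, a density-one set of the measures $\mu_n$ give mass at least $1-\epsilon_0$ to a set of length at most $\epsilon_0$. A diagonal argument finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Otherwise, for some $\delta>0$, the unclustered set $\{n:E_{n+1}-E_n\ge\delta\}$ has positive upper density. By Theorem~\ref{main}(ii), for each small $\epsilon$ there is a $J$ such that every density-one sequence contains infinitely many $n$ with $\mu_n$ $(\epsilon,J)$-concentrated. So a limit along such a sequence is singular.
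\end{proof}

We next record a simple consequence of a finite rank commutator. Write $R(z)=(H-z)^{-1}$. For any bounded operator $B$,
\begin{equation}\label{change z}
[B,R(z')]=U\,[B,R(z)]\,U,\qquad U=(H-z)R(z').
\end{equation}
In particular the rank of $[B,R(z)]$ does not depend on $z$.

\begin{lemma}\label{local}
If $\rank\,[B,R(z)]\le r$ and $I$ is an interval of length $h$, then
\[
\sum_{E_n\in I}\ \sum_{|E_m-E_n|\ge h}|\langle B\psi_n,\psi_m\rangle|^2\le144\,r\|B\|^2 .
\]
\end{lemma}

\begin{proof}
Let $z$ have imaginary part $h$ and real part the midpoint of $I$. The matrix entries of $[B,R(z)]$ are those of $B$ multiplied by $(E_m-E_n)/((E_n-z)(E_m-z))$. In the range of summation this factor has modulus at least $1/(6h)$. On the other hand $\|[B,R(z)]\|_\HS^2\le r(2\|B\|/h)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stretch}]
We show that eigenfunctions in large clusters are typically localized near four directions.

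After a change of variables, the Laplacian of the stretched polygon or surface is the operator of the form $\|\partial_1u\|^2+t\|\partial_2u\|^2$ on a fixed space. This is an analytic family of type (B), so its eigenvalues and eigenvectors can be arranged in analytic branches \cite[Ch.~VII, \S4]{Ka}. For $t$ outside a countable set, any two eigenvalue branches that meet at $t$ are identical. For such $t$ and any eigenbasis, put $W_{nm}=\langle\partial_2\psi_n,\partial_2\psi_m\rangle$. Perturbation theory gives $W_{nm}=0$ when $n\ne m$ and $E_n=E_m$, and
\[
E_n''(t)=2\sum_{E_m\ne E_n}\frac{|W_{nm}|^2}{E_n-E_m}.
\]
Let $S_N(t)=\sum_{n\le N}(N+1-n)E_n(t)$. Pairing the terms $(n,m)$ and $(m,n)$ gives
\begin{equation}\label{pressure}
-S_N''(t)\ge2\sum_{n\le N}\ \sum_{E_m>E_n}\frac{|W_{nm}|^2}{E_m-E_n}.
\end{equation}
Each sum $E_1+\dots+E_l$ is an infimum of non-decreasing affine functions of $t$. So $S_N$ is concave and non-decreasing, and $0\le S_N(t)\le C(1+t)N^3$. Hence $\int_I|S_N''|\,dt\le C_IN^3$ on compact intervals $I\subset(0,\infty)$. By Fatou's lemma, for almost every $t$ there is a sequence $N_i\to\infty$ along which $|S_N''(t)|\le CN^3$. This sequence does not depend on the eigenbasis. Fix such a $t$, and let $N=N_i$ be large.

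Take the operator \eqref{A2} on the stretched surface. Its matrix entries are
\[
A_{nm}=\frac{tW_{nm}}{\sqrt{(E_n+1)(E_m+1)}},
\]
and the variance of $\nu_n$ is $\sum_{m\ne n}|A_{nm}|^2$. Partition the line into intervals of length $h\le1$. Call $n\le N$ \emph{crowded} if the interval containing $E_n$ contains more than $L$ of $E_1,\dots,E_N$. There are at most $N/L$ such intervals. Use \eqref{pressure} for the terms with $0<|E_m-E_n|<h$, and Lemma~\ref{local} for the others. This gives
\[
\sum_{\substack{\epsilon N\le n\le N\\ n\text{ crowded}}}\Var(\nu_n)\le\Big(\frac{Ch}{\epsilon^2}+\frac{144r}L\Big)N\le\epsilon^3N
\]
for suitable $h$ and $L$ depending on $\epsilon$ but not on $N$.

By Chebyshev's inequality, $m(\nu,\delta)\le4\epsilon+4\epsilon^{-2}\Var(\nu)$ when $\delta\le\epsilon^2$. So the crowded indices contribute $O(\epsilon N)$ to $\sum_{n\le N}m(\nu_n,\delta)$. The other indices have at most $L(2+1/h)$ eigenvalues in each unit interval. By Theorem~\ref{abstract} with $Y_0=1$, they too contribute $O(\epsilon N)$, for a sufficiently small $\delta$ independent of $N$. We conclude by \eqref{fixed delta} and \eqref{conc}. The last assertion of the theorem follows as in the proof of Corollary~\ref{cor}.
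\end{proof}

\section{Proof of Theorem \ref{abstract}}\label{proof abstract}

Suppose that the theorem fails for some $r,K,\epsilon$. Then there is a sequence of counterexamples with $\eta\to0$. Limits without further indication are taken along this sequence or a subsequence, and we omit its index.

\subsection{Rescaling}
Given $E^*,x^*\in\R$ and $Y>0$, put
\[
H'=(H-E^*)/Y,\qquad A'=Y(A-x^*).
\]
From now on $R(z)=(H'-z)^{-1}$ and $G(w)=(A'-w)^{-1}$. The operator
\begin{equation}\label{GBG}
[G(w),R(z)]=G(w)\,[R(z),A']\,G(w)
\end{equation}
has rank at most $r$. The formula $\tau(\phi\otimes f)=\Tr\phi(H')f(A')$ defines a positive Radon measure $\tau$ on the $(E,x)$-plane. For a continuous function $\phi(E)=O(E^{-2})$ let
\begin{equation}\label{T}
T_\phi(w)=Z(w)\,(H'-\ii)^2\phi(H')\,Z(w),\qquad Z(w)=[G(w),R(\ii)].
\end{equation}
Let $\Pi_l$ be the spectral projection of $H'$ onto $[-l,l]$, and let $p_z(E)=P_{\Im z}(E-\Re z)$. For $l,L\in\N$, $z\in\Z+\ii\N$ and $w\in\Q+\ii\Q_{>0}$ put
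\[
\alpha(l,L)=\max_\pm\|(1-\Pi_{l+L})G(\pm\ii)\Pi_l\|,\qquad\beta(l,z,w)=\|\Pi_lT_{p_z}(w)\Pi_l\| .
\]
Fix smooth functions $0\le\chi_l\le1$, equal to $1$ on $[-l,l]$ and supported in $[-l-1,l+1]$. Finally, for any Radon measure $\tau$ on the plane, the vague limit
\[
\rho_x=\lim_{\delta\to0}\frac1{2\delta}\,\tau\big(\,\cdot\times[x-\delta,x+\delta]\big)
\]
exists for almost every $x$, by Lebesgue's differentiation theorem.

\begin{proposition}\label{zoom}
Along a subsequence, $E^*,x^*,Y$ can be chosen so that $\tau$ converges vaguely, all the numbers $\alpha$ and $\beta$ converge in $[0,\infty]$, and the limits have the following properties.
\begin{itemize}
\item[(a)] For almost every $x$ we have $\rho_x=c(x)\,dE$, and $c(x)>0$ on a set of positive measure.
\item[(b)] $\inf_L\alpha(l,L)=0$ for every $l$.
\item[(c)] $\inf_z\beta(l,z,w)=0$ for all $l$ and $w$.
\end{itemize}
\end{proposition}

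\begin{proof}
Put $u=\frac13\log(1/\eta)$. Choose $E^*\in[0,M]$, $x^*\in[-2,2]$ and $\log(Y/Y_0)\in[u,2u]$ independently and uniformly. Then $Y\to\infty$, $Y/M\to0$ and $\eta Y/Y_0\to0$, all uniformly. For fixed $0\le\phi\in C_c(\R)$ we eventually have
\begin{equation}\label{intensity}
\EE\,\tau(\phi\otimes f)\le K\int\phi\int f\qquad\text{for all }f\ge0 .
\end{equation}
So the laws of $(\tau,\alpha,\beta)$ are tight, and we may assume that they converge. Every point in the support of the limit law is a limit of actual values along a subsequence. It therefore suffices to show that (a)--(c) hold together with positive probability under the limit law.

\smallskip
\emph{Proof of (a).} Shifting $E^*$ by $Yt$, shifting $x^*$ by $t/Y$, or multiplying $Y$ by $\lambda$ changes the law of the parameters by $o(1)$ in total variation. So the limit law of $\tau$ is invariant under translations of the plane and under the maps $(E,x)\mapsto(E/\lambda,\lambda x)$.

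By invariance in $x$, the measure $\rho_0$ exists almost surely. It is a stationary random measure on $\R$, with finite intensity by \eqref{intensity} and Fatou's lemma. It has the same law as $\lambda^{-1}\rho_0(\lambda\,\cdot)$ for every $\lambda>0$. By the ergodic theorem, the latter converges almost surely to a multiple of Lebesgue measure as $\lambda\to\infty$. Hence $\rho_0=c(0)\,dE$ almost surely.

To see that $c(0)>0$ with positive probability, fix $\delta>0$. Before passing to the limit,
\[
\tau(\chi_1\otimes P_\delta)\ge\frac1Y\sum_{n\in\cN,\ |E_n-E^*|\le Y}\min\big(1,\nu_n*P_{\delta/Y}(x^*)\big).
\]
The right side is at most $3K$. Its expectation given $Y$ is at least
\[
\frac1{4M}\sum_{n\in\cN}m(\nu_n,\delta/Y)-o(1)\ge\frac\epsilon4-o(1),
\]
because eventually $\delta/Y\ge\eta/Y_0$. By \eqref{intensity}, replacing $P_\delta$ by $\chi_1P_\delta$ costs $O(\delta)$ in expectation. So under the limit law
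\[
\EE\min\big(1,\tau(\chi_1\otimes\chi_1P_\delta)\big)\ge\frac\epsilon{12K}-O(\delta).
\]
Letting $\delta\to0$ gives $\EE\min(1,\rho_0(\chi_1))>0$. By invariance in $x$ and Fubini's theorem, (a) holds with positive probability.

\smallskip
\emph{Proof of (b).} Fix $Y$ and $x^*$. Cover $[0,2M]$ by $O(M/YL)$ intervals of length $YL$, and apply Lemma~\ref{local} to $G(\pm\ii)$ on each. A given $E_n$ lies within $lY$ of $E^*$ with probability at most $2lY/M$. Bounding the operator norm by the Hilbert--Schmidt norm, we get $\EE\,\alpha(l,L)^2\le Crl/L$ eventually. So (b) holds almost surely.

\smallskip
\emph{Proof of (c).} Fix $l$, $w$ and a large integer $S$. Choose $s$ uniformly in $\{S+1,\dots,2S\}$, put $L=2^s$, and choose $v$ uniformly in $\{1,\dots,L\}$. Put $z=v+\ii L$. For each $S$ there are finitely many values of $z$. So (c) holds almost surely if we show, for every $\kappa>0$, that
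\begin{equation}\label{goal}
\lim_{S\to\infty}\limsup_{\eta\to0}\PP\big(\beta(l,z,w)>\kappa\big)=0 .
\end{equation}

Let $B_z=[R(z),A']$, so that $\|B_z\|\le2Y/L$ and $B_z^*=-B_{\bar z}$. Let $Q$ be the orthogonal projection onto the sum of the ranges of $B_z$ and $B_{\bar z}$. It has rank at most $2r$, and $B_z=QB_zQ$. By \eqref{change z} and \eqref{GBG},
\[
T_{p_z}(w)=\frac L\pi\,U_z\,G(w)B_zG(w)^2B_{\bar z}G(w)\,U_{\bar z},\qquad U_z=(H'-z)R(\ii).
\]
For $L\ge l$, both $\Pi_lU_z$ and $\Pi_lU_{\bar z}$ have norm at most $3L$. Hence $\beta(l,z,w)\le12\beta_1\beta_2$, where
\[
\beta_1=LY\big(\|\Pi_lG(w)Q\|_\HS^2+\|\Pi_lG(\bar w)Q\|_\HS^2\big),\qquad\beta_2=Y\|QG(w)^2Q\| .
\]

The projection $Q$ depends on the parameters only through the unscaled spectral parameter $\zeta=E^*+Yz$. For fixed $S$, the law of $(\zeta,x^*,s,v)$ is within $o(1)$, in total variation, of a law under which $\zeta$ is independent of $(x^*,s,v)$. We may therefore fix $\zeta$, and with it $Q$, and set $Y=\Im\zeta/L$ and $E^*=\Re\zeta-Yv$.

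As $v$ runs through $1,\dots,L$, the projections $\Pi_l$ add up to at most $2l+1$. Also $\int_\R\|G(w)Q\|_\HS^2\,dx^*\le2r\pi/(Y\Im w)$, and likewise for $\bar w$. So $\EE\beta_1\le C(r,l,w)$. It remains to show that $\beta_2\to0$ in probability as $S\to\infty$, uniformly in all other data.

We have $\beta_2=Y^{-1}\|Q(A-x^*-w/Y)^{-2}Q\|$. Put $h_s=\Im w/Y=2^s\Im w/\Im\zeta$. By polarization, $\beta_2$ is bounded by a constant times a sum of $O(r^2)$ terms
\[
h_s\big|F'(x^*+\Re w/Y+\ii h_s)\big|,\qquad F(\omega)=\int\frac{d\sigma(t)}{t-\omega},
\]
where each $\sigma$ is a probability measure independent of $(x^*,s,v)$.

For $\lambda>0$ let $g=F/(F+\ii\lambda)$. Since $\Im F>0$ in the upper half-plane, we have $|g|^2\le\Re g$ there. Since $g(\ii y)\sim1/(\lambda y)$ as $y\to\infty$, the positive harmonic function $\Re g$ is the Poisson integral of a measure of mass $\pi/\lambda$. Thus
\[
\int_\R|g(x+\ii h)|^2dx\le\pi/\lambda\qquad\text{for all }h>0 .
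\]
This has two consequences. First, $|F(x+\ii h)|\le\lambda$ outside a set of $x$ of measure at most $4\pi/\lambda$. Second, $g$ lies in the Hardy space, so by Plancherel's theorem and the geometric growth of $h_s$,
\[
\sum_sh_s^2\int_\R|g'(x+\ii h_s)|^2dx\le C/\lambda .
\]
Where $|F|\le\lambda$ we have $|F'|\le4\lambda|g'|$. Hence
\[
\PP\big(h_s|F'|>\kappa\big)\le\frac\pi\lambda+\frac{C\lambda}{S\kappa^2}.
\]
Taking $\lambda=\sqrt S$ proves \eqref{goal}.
\end{proof}

\subsection{The limiting operators}
Take the sequence given by Proposition~\ref{zoom}, and form the ultraproduct of the underlying Hilbert spaces along a non-principal ultrafilter. A bounded sequence of operators acts on it, with norm the limit of the norms. This action respects sums, products, adjoints and bounds on the rank.

The sequences $\phi(H')$ and $f(A')$ define two representations of $C_0(\R)$. Let $\cK$ be the closed span of the ranges of the first. On $\cK$ that representation is the functional calculus of a self-adjoint operator, which we now call $H$. By (b), $\cK$ is invariant under $G(\pm\ii)$, and hence under the whole second representation. We restrict all operators to $\cK$.

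The second representation has the form $f\mapsto f(A)$, where $A$ is self-adjoint on a closed subspace of $\cK$ and $f(A)$ is zero on the complement of that subspace. We keep the notation $R(z)$, $G(w)$, $Z(w)$ and $T_\phi(w)$ for the limiting operators, and write $\chi_l$ for $\chi_l(H)$. Formula \eqref{T} persists, $\rank Z(w)\le r$, and
\begin{equation}\label{ImG}
\Im G(w)=\Im w\;G(w)G(\bar w).
\end{equation}

We claim that for $\phi,f\in C_c^\infty(\R)$,
\begin{equation}\label{HS}
\|\phi(H)f(A)\|_\HS^2=\tau(|\phi|^2\otimes|f|^2).
\end{equation}
This holds before the limit. There, for $l$ large,
\[
\phi(H')f(A')=\phi(H')\chi_l(A')\cdot\chi_l(H')f(A')+\phi(H')\,[\chi_l(H'),\chi_l(A')]\,f(A').
\]
The first term is a product of two operators of bounded Hilbert--Schmidt norm. The commutator in the second has bounded trace norm. This follows from the Helffer--Sj\"ostrand formula in each variable, since $[G(w),R(z)]$ has trace norm at most $2r/|\Im z\Im w|$. So the operators $\phi(H')f(A')$ have bounded trace norm. They are therefore uniformly approximable, in Hilbert--Schmidt norm, by operators of bounded rank, and \eqref{HS} passes to the limit.

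We now use two classical theorems on boundary values.
\begin{itemize}
\item \emph{Birman--\`Entina} (\cite{BE}, \cite[Ch.~6, \S1]{Ya}). Let $A$ be self-adjoint and $F$ Hilbert--Schmidt. Then for almost every $x$, the operator $F(A-w)^{-1}F^*$ has a limit in Hilbert--Schmidt norm as $w\to x$ non-tangentially from the upper half-plane. Its imaginary part converges in trace norm along $w=x+\ii\delta$.
\item \emph{Luzin--Privalov} (\cite[Ch.~III]{Koo}). A holomorphic function on the upper half-plane that has non-tangential limit zero on a set of positive measure vanishes identically.
\end{itemize}
Apply the first with $F=\chi_l(H)\chi_L(A)$. The difference $\chi_lG(w)\chi_l-FG(w)F^*$ is holomorphic across $(-L,L)$ and self-adjoint there. We obtain the following for almost every $x$. For all $\phi,\phi'\in C_c(\R)$, the operator $\phi(H)G(w)\phi'(H)$ has a non-tangential limit in norm at $x$. Moreover the operators
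\[
\Psi_l(x)=\lim_{\delta\to0}\chi_l\Im G(x+\ii\delta)\chi_l
\]
are non-negative and of trace class. By \eqref{HS} and (a),
\begin{equation}\label{flat}
\Tr\phi(H)\Psi_l(x)=\pi c(x)\int\phi\qquad\text{if }\operatorname{supp}\phi\subset[-l,l].
\end{equation}
We will show that $c(x)=0$ almost everywhere, contradicting (a).

\subsection{An exact relation}
Let $\mathscr A$ be the algebra of holomorphic functions on the upper half-plane that have finite non-tangential limits almost everywhere. The finite rank of $Z(w)$ turns the approximate vanishing in (c) into an identity.

\begin{lemma}\label{relation}
There are $\phi_0,\dots,\phi_d\in C_c(\R)$ and $\Delta_0,\dots,\Delta_d\in\mathscr A$ such that $\phi^w=\sum_j\Delta_j(w)\phi_j$ satisfies $T_{\phi^w}(w)=0$ for all $w$ in the upper half-plane, while $w\mapsto\int\phi^w$ is not identically zero.
\end{lemma}

\begin{proof}
The space $\cW(w)=\{T_\phi(w):\phi\in C_c(\R)\}$ has dimension at most $r^2$. So the affine subspace
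\[
\cW_1(w)=\Big\{T_\phi(w):\phi\in C_c(\R),\ \int\phi=1\Big\}
\]
is closed. It contains each $T_{p_z}(w)$, because $T_{\chi_lp_z}(w)\to T_{p_z}(w)$ and $\int\chi_lp_z\to1$ as $l\to\infty$. By finite dimensionality, $T\mapsto\|\chi_lT\chi_l\|$ is a norm on $\cW(w)$ for large $l$. Thus (c) gives
\begin{equation}\label{zero}
0\in\cW_1(w)\qquad\text{for all }w\in\Q+\ii\Q_{>0}.
\end{equation}

Let $d=\max_w\dim\cW(w)$. Choose $\phi_1,\dots,\phi_d\in C_c(\R)$, and vectors $u_i,v_i$ of bounded spectral support for $H$, such that
\[
\Delta_0(w)=\det\big(\langle T_{\phi_j}(w)u_i,v_i\rangle\big)_{1\le i,j\le d}
\]
is not identically zero. (If $d=0$, take $\Delta_0=1$.) Choose $w_0\in\Q+\ii\Q_{>0}$ with $\Delta_0(w_0)\ne0$. By \eqref{zero} there is $\phi_0\in C_c(\R)$ with $\int\phi_0=1$ and $T_{\phi_0}(w_0)=0$.

Where $\Delta_0(w)\ne0$, the operators $T_{\phi_1}(w),\dots,T_{\phi_d}(w)$ form a basis of $\cW(w)$. Cramer's rule then gives a relation $\sum_{j=0}^d\Delta_j(w)T_{\phi_j}(w)=0$, which extends to all $w$ by continuity. The $\Delta_j$ are polynomials in the functions $\langle T_{\phi_j}(w)u_i,v_i\rangle$, and these lie in $\mathscr A$ by the boundary behaviour of $G$ just established. At $w_0$ we have $\Delta_1=\dots=\Delta_d=0$, so $\int\phi^{w_0}=\Delta_0(w_0)\ne0$.
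\end{proof}

\subsection{Passage to the boundary}
By the Luzin--Privalov theorem, for almost every $x$ the limit $\phi^x=\lim_{\delta\to0}\phi^{x+\ii\delta}$ exists and has non-zero integral. Fix such an $x$ at which the boundary statements for $G$, including \eqref{flat}, also hold. Choose $l$ so that all $\phi_j$ are supported in $[-l,l]$. Write
\[
w=x+\ii\delta,\quad\chi=\chi_l,\quad\tilde\chi=(H-\ii)\chi_l,\quad R=R(\ii),\quad\Psi=\Psi_l(x).
\]
Using $Z=GR-RG$ and \eqref{ImG}, we compute
\begin{align*}
X_1&:=\delta\,\chi G(\bar w)Z(w)\tilde\chi=\chi\Im G(w)\chi-\delta\,\chi G(\bar w)RG(w)\tilde\chi,\\
X_2&:=-\delta\,\tilde\chi Z(w)G(\bar w)\chi=\chi\Im G(w)\chi-\delta\,\tilde\chi G(w)RG(\bar w)\chi .
\end{align*}
The last term on each line tends to zero in norm as $\delta\to0$. To see this, split $R=\chi_LR\chi_L+(1-\chi_L^2)R$. The first part contributes $O_L(\delta)$, since $\phi(H)G(w)\phi'(H)$ stays bounded for compactly supported $\phi,\phi'$. The second part has norm at most $1/L$. It contributes $O(1/L)$, since
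\[
\delta\|G(w)\phi(H)\|^2=\delta\|G(\bar w)\phi(H)\|^2=\|\phi(H)^*\Im G(w)\phi(H)\|
\]
stays bounded. As $L$ is arbitrary, both $X_1$ and $X_2$ tend to $\Psi$.

By Lemma~\ref{relation},
\[
X_1\,\phi^w(H)\,X_2=-\delta^2\,\chi G(\bar w)\,T_{\phi^w}(w)\,G(\bar w)\chi=0 .
\]
Letting $\delta\to0$ gives $\Psi\phi^x(H)\Psi=0$. So the compression of $\phi^x(H)$ to the closure of the range of $\Psi$ vanishes, and $\Tr\phi^x(H)\Psi=0$. By \eqref{flat} this trace equals $\pi c(x)\int\phi^x$. Hence $c(x)=0$ for almost every $x$. This contradicts Proposition~\ref{zoom}(a) and proves Theorem~\ref{abstract}. \qed

\begin{thebibliography}{99}

\bibitem{BE} M.~Sh.~Birman and S.~B.~\`Entina, The stationary method in the abstract theory of scattering, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} \textbf{31} (1967), 401--430.

\bibitem{Bo} E.~Bogomolny, Random matrices associated with general barrier billiards, \emph{J. Phys. A} \textbf{55} (2022), 254002.

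\bibitem{BGS} E.~Bogomolny, U.~Gerland and C.~Schmit, Models of intermediate spectral statistics, \emph{Phys. Rev. E} \textbf{59} (1999), R1315--R1318.

\bibitem{BS} E.~Bogomolny and C.~Schmit, Structure of wave functions of pseudointegrable billiards, \emph{Phys. Rev. Lett.} \textbf{92} (2004), 244102.

\bibitem{DG} J.~J.~Duistermaat and V.~W.~Guillemin, The spectrum of positive elliptic operators and periodic bicharacteristics, \emph{Invent. Math.} \textbf{29} (1975), 39--79.

\bibitem{EH} P.~Erd\H os and R.~R.~Hall, On the angular distribution of Gaussian integers with fixed norm, \emph{Discrete Math.} \textbf{200} (1999), 87--94.

\bibitem{Fo} G.~Forni, Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus, \emph{Ann. of Math.} \textbf{146} (1997), 295--344.

\bibitem{FU} O.~Friedland and H.~Uebersch\"ar, Scarred quasimodes on translation surfaces, arXiv:1812.08467.

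\bibitem{Fu} H.~Furstenberg, Ergodic fractal measures and dimension conservation, \emph{Ergodic Theory Dynam. Systems} \textbf{28} (2008), 405--422.

\bibitem{Ha} A.~Hassell, Ergodic billiards that are not quantum unique ergodic (with an appendix by A.~Hassell and L.~Hillairet), \emph{Ann. of Math.} \textbf{171} (2010), 605--618.

\bibitem{HK} L.~Hillairet and A.~Kokotov, Krein formula and $S$-matrix for Euclidean surfaces with conical singularities, \emph{J. Geom. Anal.} \textbf{23} (2013), 1498--1529.

\bibitem{HM} K.~Hippi and S.~Mikkelsen, Quantum mixing for eigenfunctions of rational polygons in configuration space, arXiv:2608.11728.

\bibitem{Ka} T.~Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem{KeU} J.~P.~Keating and H.~Uebersch\"ar, Multifractal eigenfunctions for a singular quantum billiard, arXiv:2103.13448.

\bibitem{Koo} P.~Koosis, \emph{Introduction to $H_p$ spaces}, 2nd ed., Cambridge University Press, 1998.

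\bibitem{Ko} S.~Kotani, Jacobi matrices with random potentials taking finitely many values, \emph{Rev. Math. Phys.} \textbf{1} (1989), 129--133.

\bibitem{KuU} P.~Kurlberg and H.~Uebersch\"ar, Superscars in the \v Seba billiard, \emph{J. Eur. Math. Soc.} \textbf{19} (2017), 2947--2964.

\bibitem{LB} \v C.~Lozej and E.~Bogomolny, Intermediate spectral statistics of rational triangular quantum billiards, arXiv:2405.05783.

\bibitem{MR} J.~Marklof and Z.~Rudnick, Almost all eigenfunctions of a rational polygon are uniformly distributed, \emph{J. Spectr. Theory} \textbf{2} (2012), 107--113.

\bibitem{MT} H.~Masur and S.~Tabachnikov, Rational billiards and flat structures, in \emph{Handbook of dynamical systems}, Vol.~1A, North-Holland, 2002, 1015--1089.

\bibitem{RB} P.~J.~Richens and M.~V.~Berry, Pseudointegrable systems in classical and quantum mechanics, \emph{Physica D} \textbf{2} (1981), 495--512.

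\bibitem{Ya} D.~R.~Yafaev, \emph{Mathematical scattering theory: general theory}, Transl. Math. Monogr. \textbf{105}, Amer. Math. Soc., 1992.

\bibitem{ZZ} S.~Zelditch and M.~Zworski, Ergodicity of eigenfunctions for ergodic billiards, \emph{Comm. Math. Phys.} \textbf{175} (1996), 673--682.

\end{thebibliography}

\end{document}
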